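\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\F{{\mathcal F}}
\def\RR{{\mathcal R}}
\def\e{\varepsilon}
\def\ue{{\mathbf u}}
\def\be{{\mathbf b}}
\def\ve{{\mathbf v}}
\def\we{{\mathbf w}}
\def\ze{{\mathbf z}}
\def\We{{\mathbf W}}
\def\Ze{{\mathbf Z}}
\def\Ye{{\mathbf Y}}
\def\He{{\mathbf H}}
\def\de{{\mathbf d}}
\def\gb{{\mathbf g}}
\def\me{{\mathbf m}}
\def\ee{{\mathbf e}}
\def\ph{{\boldsymbol\phi}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Plane stationary flow of a conducting fluid past an obstacle at arbitrary Reynolds numbers}
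\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Since Leray's work of 1933, the main obstruction to constructing plane stationary flows past an obstacle has been the possible loss of the condition at infinity. We overcome it for an electrically conducting fluid. For every obstacle, every velocity $\ue_\infty$ and every magnetic field $\be_\infty\notin\{0,\pm\ue_\infty\}$, however weak, the stationary MHD system has a $D$-solution which tends uniformly to $(\ue_\infty,\be_\infty)$. No smallness or symmetry is assumed. The proof develops the blow-down argument of Korobkov and Ren \cite{KR}, with a rigidity theorem for the limiting ideal flow in place of their smallness condition.
\end{abstract}

\section*{Introduction}

Let $U\subset\R^2$ be a bounded Lipschitz domain and $\Omega=\R^2\setminus\bar U$. The stationary flow of a viscous conducting fluid past the cylinder with cross-section $U$, in a uniform magnetic field, is governed by the system
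\begin{equation}\label{MHD}
\left\{
\begin{aligned}
&-\nu\Delta\ue+(\ue\cdot\nabla)\ue+\nabla p=j\,\be^\perp,\quad \dv\ue=0 &&\text{in }\Omega,\\
&j:=\curl\be=\sigma\,(E+\ue\times\be),\quad \dv\be=0 &&\text{in }\R^2,\\
&\ue=0 &&\text{in }\bar U,\\
&\ue(x)\to\ue_\infty,\quad \be(x)\to\be_\infty &&\text{as }|x|\to\infty.
\end{aligned}\right.
\end{equation}
Here $\be^\perp=(-b_2,b_1)$, $\ue\times\be=u_1b_2-u_2b_1$, and $\nu>0$ is the viscosity. The conductivity $\sigma$ is a constant $1/\eta>0$ in $\Omega$. In $U$ it is any bounded nonnegative function, so the body may be an insulator or a conductor, and the field lines pass through it. The electric field $E$ of a plane stationary flow is constant. Since the current must vanish at infinity,
$$E=-\ue_\infty\times\be_\infty .$$
A \emph{$D$-solution} is a weak solution with $\ue,\be\in H^1_{loc}(\R^2)$ and $\nabla\ue,\nabla\be\in L^2(\R^2)$.

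For $\be\equiv0$ this is the classical problem of flow past an obstacle. Leray \cite{Leray} constructed $D$-solutions of the equations, but could not verify the condition at infinity, because the Dirichlet integral does not control a function at infinity in the plane. By the work of Gilbarg--Weinberger \cite{GW}, Amick \cite{Amick} and Korobkov--Pileckas--Russo \cite{KPR}, these solutions tend to \emph{some} constant. At small Reynolds numbers, Finn and Smith \cite{FS} solved the problem by perturbation, and Korobkov and Ren \cite{KR} proved that Leray's solution has the right limit. The method of \cite{KR} was developed further in \cite{GKR,KR2,KZ}. The case of arbitrary Reynolds numbers is on Yudovich's list \cite{Y} and remains open.

The problem for a conducting fluid has been studied by linearization and formal asymptotics since about 1960, see \cite{GC,Ha}. It has the same difficulty at infinity, and two more. First, the Lorentz force destroys the maximum principles for the vorticity and the Bernoulli pressure, on which the theory of plane $D$-solutions is built. Second, Leray's bound for the Dirichlet integral does not follow from the usual Hopf cut-off, since $\be$ does not vanish on $\partial\Omega$. Even in bounded domains, the standard existence theorem \cite{GMP} asks for a small boundary velocity. The results on plane $D$-solutions of the MHD system that we know of are Liouville theorems under additional smallness or integrability conditions \cite{WW,DHS}. To our knowledge, the following question has been open.

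\smallskip
\emph{Is problem \eqref{MHD}, including the condition at infinity, solvable without restrictions on the size of the data?}
\smallskip

\begin{theorem}\label{main}
{\sl Let $\nu,\eta>0$ and $\ue_\infty,\be_\infty\in\R^2$ be arbitrary, with
\begin{equation}\label{nondeg}
\be_\infty\ne0,\qquad \be_\infty\ne\pm\ue_\infty .
\end{equation}
Then \eqref{MHD} has a $D$-solution. The convergence in \eqref{MHD}$_4$ is uniform, and
\begin{equation}\label{rate}
\int_{B_R(x)}\bigl(|\ue-\ue_\infty|^2+|\be-\be_\infty|^2\bigr)\le CR\qquad\text{for all }x\in\R^2,\ R\ge1 .
\end{equation}}
\end{theorem}

Thus, for a given stream, at most three values of the field are left out. The value $\be_\infty=0$ is Leray's problem itself. We do not solve it, as our estimates are not uniform when $\be_\infty\to0$. For $\be_\infty=\pm\ue_\infty$ one of the two Alfv\'en waves is at rest relative to the body, a case already found to be singular in \cite{GC}.

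The proof starts from the idea of \cite{KR}. A loss of the condition at infinity must take place at a very large scale. After rescaling, the viscosity disappears and one sees an ideal flow with finite Dirichlet integral. In \cite{KR} this is an Euler flow, whose pressure is estimated by the div-curl lemma, and the conclusion is drawn from the smallness of the Reynolds number. One cannot simply argue that the Euler flow is trivial, since a uniform stream can carry a localized eddy such as the Lamb--Chaplygin dipole.

Our main observation is that a magnetic field does make the blow-down limit trivial, whatever its size (Theorem~\ref{rigid}). If $E\ne0$, the stream function and the magnetic potential have a constant nonzero Jacobian, and this leads to a weighted energy identity with a sign. If $E=0$, the resistivity leaves a trace in the limit: there are no closed field lines. This is the flux expulsion of \cite{We}.

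Three estimates are needed to reach the blow-down limit. The first bounds the field near the body by the square root of the Dirichlet integral. It is a counterpart of the basic velocity estimate of \cite{GKR}. We prove it without maximum principles, by integrating the div-curl bound for the pressure along characteristics. The second bounds the Dirichlet integral by Leray's contradiction argument. The third shows that smallness at one scale spreads to all larger scales.

Several other devices are borrowed. For $E\ne0$, the third estimate uses the separation of Alfv\'en waves \cite{BSS} through an interaction functional of Glimm--Bony type \cite{Bo}. For $E=0$, it uses a variant of an anisotropic Riesz transform inequality of Sun and Zhang \cite{SZ}. Truncated stream functions, which enter our second estimate, also appear as test functions in \cite{SZ}. The weight in Theorem~\ref{rigid} is related to Alinhac's ghost weight \cite{Al}.

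Section~\ref{s1} fixes the notation and the approximate problem. Section~\ref{s2} treats the ideal equations. The three estimates occupy Sections~\ref{s3}--\ref{s5}. The blow-down is carried out in Section~\ref{s6}, and Theorem~\ref{main} is proved in Section~\ref{s7}.

\section{Notations and preliminaries}\label{s1}

\subsection{Notations and two known lemmas}

After a change of the unit of length we have $\bar U\subset B_{1/2}$. Condition \eqref{nondeg} is always assumed. Constants $C$ depend only on $U,\nu,\sigma,\ue_\infty,\be_\infty$. We write $\|\cdot\|_r$ for the $L^r$ norm, $\RR_i$ for the Riesz transforms, and $\PP$ for the Leray projection in $\R^2$.

We put $\ue=\nabla^\perp\psi$, $\be=\nabla^\perp A$, $\omega=\Delta\psi$, so that $j=\Delta A$. For solenoidal fields,
\begin{equation}\label{ident}
\begin{gathered}
(\ue\cdot\nabla)\ue=\tfrac12\nabla|\ue|^2-\omega\nabla\psi,\qquad \ue\times\be=\ue\cdot\nabla A=-\be\cdot\nabla\psi,\\
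\nabla^\perp(\ue\times\be)=(\ue\cdot\nabla)\be-(\be\cdot\nabla)\ue,\qquad \dv(\ue\otimes\be)=(\ue\cdot\nabla)\be .
\end{gathered}
\end{equation}
The Els\"asser variables are
$$\ze^\pm=\ue\pm\be,\qquad \we^\pm=\ze^\pm-\ze^\pm_\infty,\qquad \we=(\we^+,\we^-),\qquad \Ze^\pm=\nu\ue\pm\eta\be,$$
where $\ze^\pm_\infty=\ue_\infty\pm\be_\infty\neq0$.

By $[f]_r$ we denote the convolution of $f$ with a standard radial mollifier supported in $B_r$. Then
\begin{equation}\label{moll}
|\partial_r[f]_r(x)|\le Cr^{-1}\|\nabla f\|_{L^2(B_r(x))},\qquad \|f-[f]_r\|_2\le Cr\|\nabla f\|_2 .
\end{equation}
We fix a smooth even function $\zeta$ on $\R$, nonincreasing on $[0,\infty)$, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

The first lemma is the div-curl estimate for the pressure, which is used in \cite{KR} with $\ze^+=\ze^-$.

\begin{lemma}[\cite{CLMS}]\label{hardy}
Let $\ze^\pm\in H^1_{loc}(\R^2)$ be solenoidal and constant outside a disc. Then the Newtonian potential $\pi_0$ solving $-\Delta\pi_0=\dv\bigl((\ze^-\cdot\nabla)\ze^+\bigr)$ satisfies
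$$\|\nabla^2\pi_0\|_1+\|\nabla\pi_0\|_2\le C\|\nabla\ze^+\|_2\|\nabla\ze^-\|_2 .$$
\end{lemma}

\begin{lemma}[{\cite[Lemma II.1]{DL}}]\label{DL}
Let $\be\in H^1_{loc}(\R^2)$ be solenoidal, $\tau\in L^\infty(\R^2)$, and $\be\cdot\nabla\tau:=\dv(\tau\be)\in L^2_{loc}$. Let $\varrho\in C_0^\infty(\R^2)$ be nonnegative with integral one, and $\varrho_r=r^{-2}\varrho(\cdot/r)$. Then $\be\cdot\nabla(\tau*\varrho_r)\to\be\cdot\nabla\tau$ in $L^2_{loc}$ as $r\to0$.
\end{lemma}

\subsection{The approximate problem}

Put $h=(\eta\sigma-1)E$, a bounded function vanishing in $\Omega$. Since $\ue=0$ in $U$, Ohm's law in \eqref{MHD} reads $\eta j=E+\ue\cdot\nabla A+h$.

Our invading domains are the tori $\T_L=\R^2/L\mathbb Z^2$, identified with squares centered at the origin. We add a damping $\e$ and a homotopy parameter $\lambda$, with
$$0<\e\le1,\qquad L\ge100/\e,\qquad 0\le\lambda\le1 .$$
Let $A_\infty$ be the linear function with $\nabla^\perp A_\infty=\be_\infty$. A \emph{periodic solution} is a pair $\ue=\ue_\infty+\ve$, $A=A_\infty+a$, with $\ve\in H^1(\T_L)$ solenoidal and $a\in H^2(\T_L)$, such that $\ue=(1-\lambda)\ue_\infty$ in $U$,
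\begin{equation}\label{ohm}
\eta j-\e a=E+\ue\cdot\nabla A+\lambda h\qquad\text{in }\T_L,
\end{equation}
and
\begin{equation}\label{mom}
\F(\ph):=\int\nu\nabla\ve:\nabla\ph+\bigl(\e\ve+(\ue\cdot\nabla)\ve+j\nabla A\bigr)\cdot\ph=0
\end{equation}
for all solenoidal $\ph\in H^1(\T_L)$ vanishing in $U$. By \eqref{ident}, outside $\bar U$ there is a total pressure $\pi$ with
\begin{equation}\label{els}
(\ze^\mp\cdot\nabla)\ze^\pm+\e\we^\pm+\nabla\pi=\Delta\Ze^\pm .
\end{equation}
Note that $\|\nabla\be\|_2=\|j\|_2$. We set
$$J^2=\nu\|\nabla\ve\|_2^2+\eta\|j\|_2^2+\e\|\ve\|_2^2+\e\|\nabla a\|_2^2,\qquad K=1+J,$$
and fix $\Theta_0\in C_0^\infty(B_1)$ with $\nabla^\perp\Theta_0=\ue_\infty$ in $B_{1/2}$.

\begin{lemma}\label{energy}
Every periodic solution satisfies
\begin{gather}
J^2=\lambda\int jh-\lambda\F(\nabla^\perp\Theta_0),\label{en}\\
\|a\|_2\le C\e^{-3/2}K,\qquad \e\|a\|_\infty\le C\e^{1/4}K.\label{abound}
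\end{gather}
\end{lemma}

\begin{proof}
We have
$$E+\ue\cdot\nabla A=\ve\cdot\nabla A+\ue_\infty\cdot\nabla a=\ue\cdot\nabla a+\ve\cdot\nabla A_\infty .$$
Multiply \eqref{ohm} by $j$, use $\int j\,\ue_\infty\cdot\nabla a=0$, and add \eqref{mom} with $\ph=\ve+\lambda\nabla^\perp\Theta_0$. This gives \eqref{en}. Multiplying \eqref{ohm} by $a$ gives $\e\|a\|_2\le C(1+\|\ve\|_2)$. Finally, apply $\|a\|_\infty\le C(r^{-1}\|a\|_2+r\|\nabla^2a\|_2)$ with $r=\e^{-3/4}$.
\end{proof}

\section{On solutions to the ideal MHD equations}\label{s2}

We call a continuous function on $\R^2$ \emph{monotone} if, on the closure of every bounded open set, it attains its maximum and minimum on the boundary.

\begin{theorem}\label{rigid}
{\sl Let $\we^\pm\in H^1(\R^2)$ be solenoidal and $q\in L^2(\R^2)$, and let $\ze^\pm=\ze_\infty^\pm+\we^\pm$ satisfy
\begin{equation}\label{ideal}
(\ze^\mp\cdot\nabla)\ze^\pm+\nabla q=0\qquad\text{in }\R^2 .
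\end{equation}
If $E=0$, assume also that $A$ is monotone. Then $\we=0$.}
\end{theorem}

Taking the divergence of \eqref{ideal}, we find $q=\sum\RR_i\RR_l(w^+_iw^-_l)$. Hence $\we,q\in L^r$ for all $2\le r<\infty$. The difference of the two equations shows that $\ue\times\be$ is constant. Since $\ue\times\be+E\in L^2$,
\begin{equation}\label{cross}
\ue\times\be\equiv-E .
\end{equation}

\begin{proof}[Proof of Theorem \ref{rigid} for $E\ne0$]
Put $\psi^\pm=\psi\pm A$. By \eqref{cross},
\begin{equation}\label{char}
\ze^\pm\cdot\nabla\psi^\pm=0,\qquad \ze^+\cdot\nabla\psi^-=-\ze^-\cdot\nabla\psi^+=2E .
\end{equation}
Let $f=\arctan\psi^+$ and $f'=(1+(\psi^+)^2)^{-1}$. Let $\chi_R=\zeta(|x|/R)$ and $\mathcal A_R=B_{2R}\setminus B_R$, with $R$ large. Consider
$$H=\tfrac12|\ze^+|^2-\tfrac12|\ze_\infty^+|^2=\ze^+_\infty\cdot\we^++\tfrac12|\we^+|^2 .$$
By \eqref{ideal}, the field $H\ze^-+q\ze^+\in L^2$ is solenoidal. Testing it with $f\chi_R$, we get
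\begin{equation}\label{Hzero}
2E\int\chi_Rf'H=\int f\,(H\ze^-+q\ze^+)\cdot\nabla\chi_R\to0\qquad\text{as }R\to\infty .
\end{equation}

It remains to remove the linear part of $H$. Let $\psi_\infty^\pm$ be the linear stream functions of $\ze_\infty^\pm$. As $E\ne0$, the map $(\psi_\infty^+,\psi_\infty^-)$ has a linear inverse $\mathcal L$. Define the displacement
$$\de(x)=x-\mathcal L\bigl(\psi^+(x),\psi^-(x)\bigr).$$
Then $|\nabla\de|\le C|\we|$. Since \eqref{char} also holds for the uniform state, $(\ze^+\cdot\nabla)\de=\we^+$. The field $f'\ze^+=\nabla^\perp f$ is solenoidal. So, with $\bar\de$ the mean of $\de$ over $\mathcal A_R$,
\begin{equation}\label{lin}
\Bigl|\int\chi_Rf'\we^+\Bigr|=\Bigl|\int(\de-\bar\de)\,f'\,\ze^+\cdot\nabla\chi_R\Bigr|\le\frac CR\int_{\mathcal A_R}f'\,|\de-\bar\de|\,(1+|\we|).
\end{equation}
We have $0<f'\le1$ and
$$\int\chi_{2R}f'=\frac1{2E}\int f\,\ze^-\cdot\nabla\chi_{2R}\le CR .$$
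Put $\kappa_R=\|\we\|_{L^2(\mathcal A_R)}$. The Sobolev--Poincar\'e inequality gives $\|\de-\bar\de\|_{L^r(\mathcal A_R)}\le C\sqrt r\,R^{2/r}\kappa_R$ for $r\ge2$. Using it with $r=\log R$ and with $r=2$, we bound \eqref{lin} by
$$C\kappa_R\sqrt{\log R}+C\kappa_R^2 .$$
Because $\sum_n\kappa_{2^n}^2<\infty$, this tends to zero along a sequence $R\to\infty$. Now \eqref{Hzero} yields $\int f'|\we^+|^2=0$, so $\we^+=0$. The proof for $\we^-$ is the same.
\end{proof}

For $E=0$ we need a lemma on first integrals of $\be$.

\begin{lemma}\label{first}
Let $A,\Lambda\in W^{1,4}_{loc}(\R^2)$ and $\be=\nabla^\perp A$. Suppose that $A$ is monotone, $\nabla\Lambda\in L^2$ and $\be\cdot\nabla\Lambda=0$. Then $\nabla\Lambda=0$ a.e.\ on $\{\be\ne0\}$.
\end{lemma}

\begin{proof}
Every component of a level set $\{A=\ell\}$ is unbounded. Indeed, a compact component is enclosed by a Jordan curve disjoint from the level set (Zoretti's theorem, see \cite{Wh}). On this curve $A-\ell$ has a strict sign, which contradicts monotonicity.

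The map $(A,\Lambda)$ has zero Jacobian. By the area formula for $W^{1,4}$ maps \cite{MM}, its image has measure zero. So for a.e.\ $\ell$ the set $\Lambda(\{A=\ell\})$ is null, and $\Lambda$ is constant on each component of $\{A=\ell\}$.

Any two such components meet all large circles centered at the origin. Since $\nabla\Lambda\in L^2$, the oscillation of $\Lambda$ tends to zero along some sequence of these circles. Hence all the constants are equal. Finally, $\nabla A=0$ a.e.\ on the preimage of a null set of levels. Thus $\Lambda$ equals one constant a.e.\ on $\{\be\neq0\}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid} for $E=0$]
By \eqref{nondeg}, $\ue_\infty=\mu\be_\infty$ with $\mu^2\ne1$. In view of \eqref{cross}, Lemma~\ref{first} applies to $\Lambda=\psi-\mu A$. So $\ue=\mu\be$, and therefore $\omega=\mu j$, a.e.\ on $\{\be\ne0\}$.

The Bernoulli function
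$$\Phi=q+\tfrac12\bigl(|\ue|^2-|\be|^2-|\ue_\infty|^2+|\be_\infty|^2\bigr)$$
belongs to $L^r$ for $2\le r<\infty$, and $\nabla\Phi=\omega\nabla\psi-j\nabla A$. Hence $\be\cdot\nabla\Phi=0$, and the field $\Phi\be\in L^2\cap L^4$ is solenoidal. Lemma~\ref{first}, applied to its stream function, shows that $\Phi=0$ a.e.\ on $\{\be\ne0\}$. Almost everywhere on this set we then have
$$0=\nabla\Phi=(\mu^2-1)\,j\,\nabla A,$$
so $j=0$. Also $j=0$ a.e.\ on $\{\be=0\}$. Thus $\be-\be_\infty\in L^2$ is harmonic. It follows that $\be\equiv\be_\infty\ne0$ and $\ue\equiv\mu\be_\infty$.
\end{proof}

\section{The magnetic field near the obstacle}\label{s3}

\begin{lemma}\label{local}
Every periodic solution satisfies $\|\ue\|_{H^1(B_1)}+\|\be\|_{H^1(B_1)}\le CK$.
\end{lemma}

\begin{proof}
For $\ue$ this follows from the Poincar\'e inequality, since $\ue$ is prescribed in $U$. Choose the axes so that the mean of $\be$ over $B_1$ is $M\ee_1$ with $M\ge0$. We assume that $M/K$ exceeds a large constant and derive a contradiction.

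Let $\me^\pm(r)$ be the mean of $\ze^\pm$ over $B_r$. Then
$$|\me^\pm(1)\mp M\ee_1|\le CK,\qquad |\me^\pm(2r)-\me^\pm(r)|\le CK .$$
For $\e^{-1/2}\le r\le2\e^{-1/2}$ we have $|\me^\pm(r)|\le C+C\|\we\|_2/r\le CK$. Hence there is a first integer $N$ such that, with $R=2^N$,
\begin{equation}\label{exit}
\max_\pm|\me^\pm(R)\mp M\ee_1|>M/10 .
\end{equation}
Moreover $N\ge3$, $R\le2\e^{-1/2}$ and $|\me^\pm(8R)|\le2M$. We shall prove
\begin{equation}\label{goal}
|\me^+(R)-\me^+(1)|\le CK .
\end{equation}
The same proof works for $\me^-$, and together the two bounds contradict \eqref{exit}.

\smallskip
{\sc Step 1.} {\sl The pressure.} Cut off the stream functions of $\ze^\pm$ after subtracting suitable affine functions. This gives solenoidal fields on $\R^2$ which equal $\ze^\pm$ in $B_{8R}$, are constant outside $B_{16R}$, and have Dirichlet integrals at most $CK^2$. Let $\pi_0$ be given by Lemma~\ref{hardy} for these fields, and put
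\begin{equation}\label{Hdef}
\He=\Delta\Ze^+-\e\we^+-(\ze^-\cdot\nabla)\ze^+-\nabla\pi_0 .
\end{equation}
This distribution is solenoidal in the whole disc $B_{8R}$. By \eqref{els}, it is a gradient in $\{\frac12<|x|<8R\}$. So $H_1-iH_2$ is holomorphic in this annulus, and its Laurent series has no term of order $-1$.

By the mean value property, $\He(x)=[\He]_{|x|/4}(x)$ for $|x|=1$ and $|x|=4R$. Hence \eqref{Hdef} gives $|\He|\le CMK/|x|$ on these two circles. Estimating the Laurent coefficients, we obtain
\begin{equation}\label{Hest}
|\He(x)|\le CMK\bigl(|x|^{-2}+R^{-1}\bigr),\qquad 2\le|x|\le2R .
\end{equation}

\smallskip
{\sc Step 2.} {\sl Mollification.} Put $D(x,r)=\int_{B_r(x)}|\nabla\we|^2$. By the Poincar\'e inequality,
$$\bigl|[(\ze^-\cdot\nabla)\ze^+]_r-([\ze^-]_r\cdot\nabla)[\ze^+]_r\bigr|(x)\le CD(x,r)/r .$$
Also $|\Delta[\Ze^+]_r|\le Cr^{-2}D(x,r)^{1/2}$. So for $2\le|x|\le2R$ and $r\le|x|/4$,
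\begin{equation}\label{transp}
\bigl|([\ze^-]_r\cdot\nabla)[\ze^+]_r\bigr|\le\frac{CD(x,r)}r+\frac C{r^3}+|\nabla[\pi_0]_r|+|\He|+\e|[\we^+]_r| .
\end{equation}

For $1\le n\le N-2$ define
$$d_n^2=\int_{2^{n-1}<|x|<2^{n+3}}|\nabla\we|^2,\qquad \theta_n=\frac{d_n}M+\frac{2^{-n/4}}{10}\le\frac15,\qquad r_n=2^n\theta_n^2,$$
and $\mathcal C_n=\{2^n\le x_1\le3\cdot2^n,\ |x_2|\le x_1\}$. Note that $\sum d_n^2\le CK^2$. By \eqref{moll}, in $\mathcal C_n$ we have
$$\bigl|[\ze^\pm]_{r_n}-\me^\pm(2^n)\bigr|\le CK+Cd_n\log(1/\theta_n)\le C\sqrt{MK}.$$
Therefore $|[\ze^\pm]_{r_n}\mp M\ee_1|\le M/4$ in $\mathcal C_n$. In particular, the integral curves of $[\ze^-]_{r_n}$ in $\mathcal C_n$ are graphs over the $x_1$-axis with slope at most $1/3$.

\smallskip
{\sc Step 3.} {\sl A chain of characteristics.} Start at $x^{(1)}=(2,0)$. Suppose $x^{(n)}\in\mathcal C_n$ has been chosen with $x_1^{(n)}\le\frac32\,2^n$. Let $\Gamma_n\subset\mathcal C_n$ be the integral curve of $[\ze^-]_{r_n}$ joining $x^{(n)}$ to the line $x_1=3\cdot2^n$. By Fubini's theorem,
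\begin{equation}\label{fub}
\int_{\Gamma_n}D(x,r)\,dx_1\le2r\,d_n^2\qquad\text{for }r\le2^{n-1}.
\end{equation}
Integration along vertical lines gives
$$\int_{\Gamma_n}|\nabla[\pi_0]_{r_n}|\,dx_1\le p_n:=\int_{2^{n-1}<x_1<2^{n+2}}|\nabla^2\pi_0|,\qquad \sum p_n\le CK^2 .$$
By \eqref{Hest} and \eqref{transp}, the oscillation of $[\ze^+]_{r_n}$ on $\Gamma_n$ is thus at most
$$\frac CM\bigl(d_n^2+2^{-n/2}+p_n\bigr)+CK\bigl(2^{-n}+2^n/R\bigr)+C\e2^n .$$
The sum of these numbers over $n$ is at most $CK$.

Let $\Gamma_n'$ be the part of $\Gamma_n$ where $x_1\ge2^{n+1}$. By \eqref{moll} and \eqref{fub}, for $r\le2^{n-1}$ the average of $|\partial_r[\ze^+]_r|$ over $\Gamma_n'$ is at most $Cd_n(2^nr)^{-1/2}$. We integrate this bound in $r$. If $n<N-2$, we find $x^{(n+1)}\in\Gamma_n'$ with
$$\bigl|[\ze^+]_{r_n}-[\ze^+]_{r_{n+1}}\bigr|(x^{(n+1)})\le Cd_n(\theta_n+\theta_{n+1}).$$
These jumps also add up to at most $CK$. If $n=N-2$, we find a point of $\Gamma_n'$ where $[\ze^+]_{r_n}$ is within $CK$ of $[\ze^+]_{2^{n-1}}$, hence within $CK$ of $\me^+(R)$. At the starting point $|[\ze^+]_{r_1}(x^{(1)})-\me^+(1)|\le CK$, because $r_1\ge1/100$. This proves \eqref{goal}.
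\end{proof}

\section{The total Dirichlet integral}\label{s4}

\begin{lemma}\label{dirichlet}
There is $\e_0>0$ such that $J\le C$ for all periodic solutions with $\e\le\e_0$.
\end{lemma}

\begin{proof}
Otherwise there are periodic solutions with $\e_k\to0$, $J_k\to\infty$ and $\lambda_k\to\lambda$.

\smallskip
{\sc Step 1.} {\sl The normalized limit.} By Lemma~\ref{local}, along a subsequence the fields $\hat\ue_k=\ue_k/J_k$ and $\hat\be_k=\be_k/J_k$ converge weakly in $H^1_{loc}(\R^2)$, and strongly in $L^4_{loc}$, to some $\hat\ue$ and $\hat\be$. The limits have gradients in $L^2(\R^2)$. Denote their curls by $\hat\omega$ and $\hat\jmath$. For $\Theta\in C_0^\infty(\R^2)$, \eqref{ident} gives
$$J_k^{-2}\F_k(\nabla^\perp\Theta)\to\hat\F(\Theta):=\int\hat\omega\,(\hat\ue\cdot\nabla\Theta)-\hat\jmath\,(\hat\be\cdot\nabla\Theta).$$
By \eqref{mom}, $\hat\F(\Theta)=0$ if $\Theta=0$ in $U$. By \eqref{en},
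\begin{equation}\label{minus}
\lambda\hat\F(\Theta_0)=-1 .
\end{equation}

Let $\mathcal D$ be the class of $\tau\in L^\infty(\R^2)$ with $\hat\ue\cdot\nabla\tau,\ \hat\be\cdot\nabla\tau\in L^2_{loc}$. By Lemma~\ref{DL}, it is an algebra on which both derivatives obey the Leibniz rule. The functional $\hat\F$ is defined on its compactly supported elements, and
\begin{equation}\label{adm}
\hat\F(\tau)=0\qquad\text{if $\tau\in\mathcal D$ has compact support and $\tau=0$ a.e.\ in $U$.}
\end{equation}
To see this, localize by a partition of unity. Near a point of the Lipschitz boundary $\partial U$, convolve with a kernel supported in a suitable cone, so that the result still vanishes in $U$. Then apply Lemma~\ref{DL}.

\smallskip
{\sc Step 2.} {\sl The set where the stream function stays bounded.} Since $U$ is connected, we can choose the stream function of $\ue_k$ so that $\psi_k=(1-\lambda_k)\Theta_0$ in $U$. We do \emph{not} divide it by $J_k$. Put $\hat\jmath_k=j_k/J_k$. By \eqref{ohm} and \eqref{abound},
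$$\hat\ue_k\cdot\nabla\psi_k=0,\qquad \|\hat\be_k\cdot\nabla\psi_k+\eta\hat\jmath_k\|_\infty\to0 .$$

For integers $n>\|\Theta_0\|_\infty$, let $T_n(r)=\int_0^r\zeta(r'/n)\,dr'$. Along a diagonal subsequence, we have weak convergence in $L^2_{loc}$ for every $n$:
$$\zeta(\psi_k/n)\rightharpoonup\zeta_n,\qquad T_n(\psi_k)\rightharpoonup\tau_n,\qquad \zeta(\psi_k/n)\,\hat\jmath_k\rightharpoonup\iota_n .$$
Here $\|\iota_n\|_2\le C$. Passing to the limit in the chain rule, we get $\zeta_n,\tau_n\in\mathcal D$ and
$$\hat\ue\cdot\nabla\zeta_n=\hat\ue\cdot\nabla\tau_n=0,\qquad \|\hat\be\cdot\nabla\zeta_n\|_2\le C/n,\qquad \hat\be\cdot\nabla\tau_n=-\eta\,\iota_n .$$
In $U$ we have $\zeta_n=1$ and $\tau_n=(1-\lambda)\Theta_0$.

The functions $\zeta_n$ increase to a function $\zeta_\infty$ with values in $[0,1]$, which is annihilated by both derivatives. Let $G=\{\zeta_\infty=1\}\supset U$. The powers of $\zeta_\infty$ converge to $1_G$, so
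\begin{equation}\label{inv}
\hat\ue\cdot\nabla1_G=\hat\be\cdot\nabla1_G=0 .
\end{equation}

\smallskip
{\sc Step 3.} {\sl We have $\hat\ue=0$ and $\hat\jmath=0$ a.e.\ on $G$.} The functions $\psi_k/J_k$ converge locally uniformly to a stream function $\hat\psi$ of $\hat\ue$. Clearly $\zeta_n=0$ a.e.\ on $\{\hat\psi\ne0\}$. So $\hat\psi=0$, and hence $\hat\ue=0$, a.e.\ on $G$.

Next let $\chi_R=\zeta(\log_+|x|/\log R)$, $R\ge2$. Applying \eqref{adm} to $1_G\tau_n\chi_R-(1-\lambda)\Theta_0$, we obtain
$$(1-\lambda)\hat\F(\Theta_0)=\eta\int_G\chi_R\,\hat\jmath\,\iota_n-\int_G\tau_n\,\hat\jmath\;\hat\be\cdot\nabla\chi_R .$$
We have $|\nabla\chi_R|\le C/(|x|\log|x|)$, and $\hat\be/(|x|\log|x|)\in L^2(\R^2\setminus B_2)$ by Hardy's inequality. So the last integral tends to zero as $R\to\infty$. With \eqref{minus} this gives
$$\int_G\hat\jmath\,\iota_n\le0 .$$
On the other hand, for every $\varphi\in L^2$ with bounded support, the Cauchy--Schwarz inequality yields
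$$\Bigl|\int(\hat\jmath-\iota_n)\varphi\Bigr|^2=\lim_k\Bigl|\int\bigl(1-\zeta(\psi_k/n)\bigr)\hat\jmath_k\,\varphi\Bigr|^2\le C\int(1-\zeta_n)\varphi^2 .$$
Hence $\iota_n\rightharpoonup\hat\jmath$ in $L^2(G)$, and $\int_G\hat\jmath^{\,2}\le0$.

\smallskip
{\sc Step 4.} By Step 3 and \eqref{inv}, $\hat\F(1_G\Theta_0)=0$. By \eqref{adm}, $\hat\F((1-1_G)\Theta_0)=0$. Thus $\hat\F(\Theta_0)=0$, contrary to \eqref{minus}.
\end{proof}

Fix $\e\le\e_0$. By Lemmas~\ref{energy} and~\ref{dirichlet}, a sequence of periodic solutions with $L\to\infty$ has a subsequence along which $\lambda$ converges and $(\ve,a)$ converges weakly in $H^1_{loc}\times H^2_{loc}$. We call any such limit a \emph{plane solution}. It satisfies \eqref{ohm} in $\R^2$, and \eqref{mom} for compactly supported $\ph$.

\begin{corollary}\label{plane}
Every plane solution satisfies $\we\in H^1(\R^2)$,
\begin{equation}\label{bounds}
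\|\nabla\we\|_2^2+\e\|\we\|_2^2+\|\we\|^2_{L^2(B_1)}\le C,\qquad \e\|a\|_\infty\le C\e^{1/4},
\end{equation}
and, in the whole plane,
\begin{equation}\label{whole}
(\ze_\infty^\mp\cdot\nabla)\we^\pm+\e\we^\pm+\dv(\we^\mp\otimes\we^\pm)+\nabla q=\Delta\Ze^\pm+\PP\gb^\pm .
\end{equation}
Here $q=\sum\RR_i\RR_l(w_i^+w_l^-)$, and $\gb^\pm$ are distributions with $|\langle\gb^\pm,\ph\rangle|\le C\|\ph\|_{H^1(B_1)}$.
\end{corollary}

\begin{proof}
The bounds come from Lemmas~\ref{energy}, \ref{local} and~\ref{dirichlet}. Let $\ph\in C_0^\infty(\R^2)$ be solenoidal. The value $\F(\ph)$ depends only on $\ph|_U$. So we may normalize the stream function of $\ph$ to have mean zero in $B_1$ and cut it off in $B_1\setminus B_{1/2}$. This gives $|\F(\ph)|\le C\|\ph\|_{H^1(B_1)}$.

Let $\gb$ be a Hahn--Banach extension of $\F$ with the same bound, and put $\gb^\pm=\gb\mp\lambda\nabla^\perp h$. The difference of the two sides of \eqref{whole} lies in $H^{-1}(\R^2)$, is solenoidal, and annihilates solenoidal test fields. Hence it is zero.
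\end{proof}

\section{Propagation of smallness to larger scales}\label{s5}

\begin{lemma}\label{spread}
There is $\delta\in(0,1)$, independent of $\e$ and $\lambda$, with the following property. If a plane solution satisfies $\|[\we]_s\|_\infty\le\delta$ for some $s\ge2$, then
\begin{equation}\label{strip}
\|q\|_2\le Cs,\qquad \int_{B_R(x)}|\we|^2\le C\bigl(s^2+R\log^2s\bigr)\quad\text{for all }x\in\R^2,\ R\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
The constants below do not depend on $\delta$ or $s$. We use linear coordinates $(t,y)$. If $E\ne0$, they are defined by $x=t\ue_\infty+y\be_\infty$. If $E=0$, we direct the $x_1$-axis along $\be_\infty$ and take $(t,y)=(x_1,x_2)$. In both cases $\ze_\infty^\pm\cdot\nabla t\ne0$.

\smallskip
{\sc Step 1.} {\sl The equation at scale $s$.} Let $\tilde\we(x)=\we(sx)$, and define $\tilde q,\tilde\Ze^\pm$ in the same way. Put
$$\We=[\tilde\we]_1,\qquad \Pi=\sum\RR_i\RR_l(W_i^+W_l^-),\qquad P=\|\Pi\|_2,\qquad m=\sup_t\int|\We|^2dy .$$
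The functions $\We$ and $\Pi$ belong to every $H^n(\R^2)$. In particular, $P$ and $m$ are finite.

We have $|\We|\le\delta$ and $\|\nabla\We\|_{H^1}+\|\tilde\we-\We\|_{H^1}\le C$. Consequently,
\begin{equation}\label{prod}
\|\tilde\we^-\otimes\tilde\we^+-\We^-\otimes\We^+\|_2\le C,\qquad \|\nabla(\We^-\otimes\We^+)\|_2+\|\nabla\Pi\|_2\le C\delta .
\end{equation}
Rescaling and mollifying \eqref{whole}, we get
\begin{equation}\label{Weq}
(\ze_\infty^\mp\cdot\nabla)\We^\pm+\e s\We^\pm+\dv(\We^\mp\otimes\We^\pm)+\nabla\Pi=\dv S^\pm+\PP\tilde\gb^\pm ,
\end{equation}
where $\tilde\gb^\pm(x)=s[\gb^\pm]_s(sx)$ and
$$S^\pm=s^{-1}\nabla[\tilde\Ze^\pm]_1+\We^\mp\otimes\We^\pm-[\tilde\we^\mp\otimes\tilde\we^\pm]_1+(\Pi-[\tilde q]_1)\,\mathrm{Id} .$$
By \eqref{prod}, $\|S^\pm\|_{H^1}\le C$. The fields $\tilde\gb^\pm$ are supported in $B_2$ and bounded in $C^2$. So $|\PP\tilde\gb^\pm|\le C(1+|x|)^{-2}$.

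\smallskip
{\sc Step 2.} {\sl Energy fluxes.} Multiply \eqref{Weq} by $\We^\pm$. With $e^\pm=\frac12|\We^\pm|^2$, the result is
\begin{equation}\label{cons}
\dv(e^\pm\ze_\infty^\mp+\Ye^\pm)=f^\pm,
\end{equation}
where
\begin{gather*}
\Ye^\pm=e^\pm\We^\mp+\Pi\We^\pm-S^\pm\We^\pm,\\
f^\pm=-S^\pm:\nabla\We^\pm-\e s|\We^\pm|^2+\We^\pm\cdot\PP\tilde\gb^\pm .
\end{gather*}
We have $\e s\|\We\|_2^2\le\e\|\we\|_2^2/s\le C$. The Cauchy--Schwarz inequality in $y$ gives
\begin{equation}\label{weight}
\int|\We|(1+|x|)^{-2}\le C\sqrt m .
\end{equation}
Hence $\|f^\pm\|_1\le C(1+\sqrt m)$. From the trace inequality $\sup_t\int F^2dy\le C\|F\|_2\|\nabla F\|_2$ and \eqref{prod},
$$\sup_t\int|\Ye^\pm|\,dy\le\delta m+C\sqrt{m(1+\delta P)} .$$
Now integrate \eqref{cons} over the half-planes $\{t<t_0\}$. For small $\delta$ we conclude that
\begin{equation}\label{mest}
m+\sup_t\int|\Ye^\pm|\,dy+\|f^\pm\|_1^2\le C(1+\delta P).
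\end{equation}

\smallskip
{\sc Step 3.} {\sl If $E\ne0$, then $P\le C$.} In our coordinates, \eqref{cons} reads
$$\partial_t\alpha^\pm+\partial_y\beta^\pm=f^\pm,\qquad \alpha^\pm=e^\pm+\Ye^\pm\cdot\nabla t,\qquad \beta^\pm=\mp e^\pm+\Ye^\pm\cdot\nabla y .$$
The interaction functional $I(t)=\iint_{y<y'}\alpha^+(t,y)\alpha^-(t,y')\,dy\,dy'$ tends to zero as $t\to\pm\infty$, and
$$I'=\int(\alpha^+\beta^--\alpha^-\beta^+)\,dy+\iint_{y<y'}\bigl(f^+(y)\alpha^-(y')+\alpha^+(y)f^-(y')\bigr)\,dy\,dy' .$$
Integrating in $t$ and using \eqref{mest}, we find
$$\int_{\R^2}(\alpha^+\beta^--\alpha^-\beta^+)\le C(1+P)^{3/2}.$$

Put $Q=|\We^+||\We^-|+|\Pi|+|S^+|+|S^-|$. Then $|\Ye^\pm|\le Q|\We^\pm|$. So both $e^\pm|\Ye^\mp|$ and $|\Ye^+||\Ye^-|$ are at most $\delta Q^2$, and
$$\alpha^+\beta^--\alpha^-\beta^+\ge\tfrac12|\We^+|^2|\We^-|^2-C\delta Q^2 .$$
The finite number $X=\||\We^+||\We^-|\|_2$ satisfies $P\le CX$ and $\|Q\|_2\le C(1+X)$. Therefore
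$$X^2\le C\delta X^2+C(1+X)^{3/2}.$$
For small $\delta$ this bounds $X$, and hence $P$.

\smallskip
{\sc Step 4.} {\sl If $E=0$, then $P\le C$.} Now $\ze_\infty^\pm=c^\pm\ee_1$ with $c^\pm\ne0$. In this step a hat denotes the Fourier transform. Taking the curl of \eqref{Weq} and using $W_2^\pm=\partial_1\Delta^{-1}\curl\We^\pm$, we obtain $W_2^\pm=V^\pm+O^\pm$, where
$$V^\pm=\mathcal M^\pm\Delta^{-1}\curl\dv(S^\pm-\We^\mp\otimes\We^\pm),\qquad O^\pm=\mathcal M^\pm\Delta^{-1}\curl\tilde\gb^\pm .$$
The operator $\mathcal M^\pm$ has symbol $i\xi_1/(ic^\mp\xi_1+\e s)$. It is a convolution in $x_1$ with a measure of total variation $2/|c^\mp|$. Since $|\Delta^{-1}\curl\tilde\gb^\pm|\le C(1+|x|)^{-1}$, we have
\begin{equation}\label{Oest}
\int\sup_{x_2}|O^\pm|^2\,dx_1\le C,\qquad |\hat O^\pm(\xi)|\le C|\xi|^{-1}(1+|\xi|)^{-2}.
\end{equation}

Put $X=\|V^+\|_2+\|V^-\|_2<\infty$ and $F=W_1^+W_1^-$. Each entry of $\We^\mp\otimes\We^\pm$ other than $F$ contains a factor $W_2^+$ or $W_2^-$. By \eqref{Oest}, its $L^2$ norm is at most $\delta X+C\sqrt m$. The entry $F$ enters $V^\pm$ through $\RR_2\RR_1F$, and $\Pi$ through $\RR_1\RR_1F$. So for small $\delta$,
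\begin{equation}\label{XP}
X+P\le C\bigl(\|\RR_1F\|_2+\sqrt m+1\bigr).
\end{equation}

Write $D_rF(x)=F(x+r\ee_1)-F(x)$. We use the elementary inequality
$$\frac{\xi_1^2}{|\xi|^2}\le C\int_0^{1/|\xi_2|}|e^{ir\xi_1}-1|^2\,\frac{dr}r,$$
then Plancherel's theorem in $x_1$, and then the Cauchy--Schwarz inequality in $x_2$:
\begin{align*}
\|\RR_1F\|_2^2&\le C\int_0^\infty\!\!\int_{|\xi_2|\le1/r}|\widehat{D_rF}|^2\,d\xi\,\frac{dr}r
\le C\int_0^\infty\!\!\int\Bigl(\int|D_rF|\,dx_2\Bigr)^2dx_1\,\frac{dr}{r^2}\\
&\le Cm\sum_\pm\int_0^\infty\|D_rW_1^\pm\|_2^2\,\frac{dr}{r^2}\le Cm\,\mathcal H ,
\end{align*}
where $\mathcal H=\sum_\pm\int|\xi_1||\hat W_1^\pm|^2<\infty$.

By incompressibility, $|\xi_1||\hat W_1^\pm|=|\xi_2||\hat W_2^\pm|$. With \eqref{Oest} and $\|\nabla\We\|_2\le C$, this gives
$$\mathcal H\le CX+C\sum_\pm\int\frac{|\hat W_1^\pm|}{(1+|\xi|)^2}\le CX+C(1+\mathcal H)^{1/2}.$$
The last inequality holds because $(|\xi_1|+|\xi|^2)^{-1}(1+|\xi|)^{-4}$ is integrable. Thus $\mathcal H\le C(1+X)$. By \eqref{XP} and \eqref{mest},
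$$(X+P)^2\le C(1+\delta P)(1+X),$$
which bounds $X+P$ for small $\delta$.

\smallskip
{\sc Step 5.} {\sl Conclusion.} In both cases $P+m\le C$. By \eqref{prod}, $\|\tilde q\|_2\le C$, that is, $\|q\|_2\le Cs$.

Let $\Sigma=\{|t-t_0|<R\}$ with $R\ge1$. Let $\vartheta(t)$ increase linearly from $0$ to $1$ across $\Sigma$ and be constant on either side. Testing \eqref{whole} with $\vartheta\we^\pm$ and using \eqref{bounds}, we get
\begin{equation}\label{last}
\int_\Sigma|\we|^2\le C\int_\Sigma\bigl(|\we|^2+|q|+|\nabla\we|\bigr)|\we|+CR\Bigl(1+\sum_\pm|\langle\PP\gb^\pm,\vartheta\we^\pm\rangle|\Bigr).
\end{equation}
Here
$$|\we|^2\le\delta|\we|+|\we-[\we]_s|+|\we-[\we]_s|^2,$$
and the last two terms have $L^2$ norms at most $Cs$. So the first term on the right of \eqref{last} is at most $C\delta\|\we\|_{L^2(\Sigma)}^2+Cs\|\we\|_{L^2(\Sigma)}$.

Further, $\PP\gb^\pm$ is bounded in $H^{-1}$, and $|\PP\gb^\pm|\le C|x|^{-2}$ for $|x|\ge2$. Hence
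$$|\langle\PP\gb^\pm,\vartheta\we^\pm\rangle|\le C+C\int_{2<|x|<s}\frac{|\we|}{|x|^2}+C\int_{|x|>1}\frac{|\tilde\we|}{|x|^2}\le C\log^2s .$$
For the first integral we used that the mean of $|\we|$ over $B_r$ is at most $C\log r$ for $r\ge2$. For the second we used \eqref{weight} and $\|\tilde\we-\We\|_2\le C$.

For small $\delta$ it follows that $\int_\Sigma|\we|^2\le C(s^2+R\log^2s)$. Since $t_0$ and $R$ are arbitrary, \eqref{strip} is proved.
\end{proof}

\section{Blow-down analysis and a good scale}\label{s6}

From now on $\delta$ is the number given by Lemma~\ref{spread}.

\begin{lemma}\label{blow}
There exist $s\ge2$ and $\e_1\in(0,\e_0]$ such that no plane solution with $\e\le\e_1$ satisfies $\|[\we]_s\|_\infty=\delta$.
\end{lemma}

\begin{proof}
If not, for every integer $k\ge2$ there is a plane solution with $\e_k\le k^{-8}$ and $\|[\we_k]_k\|_\infty=\delta$. As $\we_k\in L^2$, the supremum is attained at a point $x_k$. Consider the blow-down sequence
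$$\tilde\we_k(x)=\we_k(x_k+kx),\qquad \tilde q_k(x)=q_k(x_k+kx).$$
By \eqref{bounds} and \eqref{strip}, for every $R\ge1$,
$$\|\nabla\tilde\we_k\|_2+\|\tilde q_k\|_2\le C,\qquad \int_{B_R}|\tilde\we_k|^2\le C\Bigl(1+\frac{R\log^2k}k\Bigr).$$
Along a subsequence, $\tilde q_k\rightharpoonup q$ in $L^2$, and $\tilde\we_k\to\we$ weakly in $H^1_{loc}$ and strongly in $L^4_{loc}$. The limit satisfies
$$\we\in H^1(\R^2),\qquad |[\we]_1(0)|=\delta .$$
In the rescaled form of \eqref{whole}, the damping and the viscous terms carry the factors $k\e_k$ and $1/k$. The source term acts on a test field $\ph$ as
$$k^{-1}\bigl\langle\gb_k^\pm,(\PP\ph)\bigl((\cdot-x_k)/k\bigr)\bigr\rangle=O(1/k).$$
Hence the limit solves the ideal system \eqref{ideal}.

Suppose $E=0$, so that $h=0$. The functions $\tilde A_k(x)=k^{-1}\bigl(A_k(x_k+kx)-A_k(x_k)\bigr)$ converge locally uniformly to a magnetic potential $A$ of the limit. By \eqref{ohm} and \eqref{bounds}, with $\tilde\ue_k(x)=\ue_k(x_k+kx)$,
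$$\|\eta\Delta\tilde A_k-k\,\tilde\ue_k\cdot\nabla\tilde A_k\|_\infty=k\e_k\|a_k\|_\infty\le C/k .$$
Let $\mathcal U$ be a bounded open set and $\ell>\max_{\partial\mathcal U}A$. For large $k$ the function $\varphi_k=(\tilde A_k-\ell)_+1_{\mathcal U}$ lies in $H^1_0(\mathcal U)$. When we test with it, the large convective term drops out, and we get $\|\nabla\varphi_k\|_2\to0$. So $A\le\ell$ in $\mathcal U$. The same holds for $-A$, and thus $A$ is monotone.

In both cases Theorem~\ref{rigid} gives $\we=0$, a contradiction.
\end{proof}

\begin{corollary}\label{torus}
Let $s,\e_1$ be as in Lemma~\ref{blow}, and let $\e\le\e_1$. For all sufficiently large $L$, no periodic solution satisfies $\|[\we]_s\|_\infty=\delta$, whatever the value of $\lambda$.
\end{corollary}

\begin{proof}
Suppose such solutions exist with $L_k\to\infty$. Let the supremum be attained at a point $x_k$ of the fundamental square. If a subsequence of $x_k$ is bounded, we obtain a plane solution that contradicts Lemma~\ref{blow}.

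If $|x_k|\to\infty$, a subsequence of $\we_k(x_k+\cdot)$ converges to a solution $\we\in H^1(\R^2)$ of \eqref{whole} with $\gb^\pm=0$ and $|[\we]_s(0)|=\delta$. Testing with $\we^\pm$ and adding, we get
$$2\nu\|\nabla\ue\|_2^2+2\eta\|\nabla\be\|_2^2+\e\|\we\|_2^2=0 .$$
This is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

{\sc Step 1.} {\sl Periodic solutions that are small at scale $s$.} Fix $\e\le\e_1$, and take $L$ as in Corollary~\ref{torus}. Write $\ve=\ph-\lambda\nabla^\perp\Theta_0$. The unknown $Z=(\ph,a)$ then belongs to
$$\mathcal X=\{\ph\in H^1(\T_L):\ \dv\ph=0,\ \ph=0\text{ in }U\}\times H^2(\T_L).$$
Invert $-\nu\Delta+\e$ in \eqref{mom} and $-\eta\Delta+\e$ in \eqref{ohm}. The problem becomes $Z=\mathcal K_\lambda(Z)$. The map $\mathcal K$ is continuous and compact on $\mathcal X\times[0,1]$, because the embeddings $H^1\subset L^4$ and $L^{4/3}\subset H^{-1}$ are compact on the torus.

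By Lemmas~\ref{energy} and~\ref{dirichlet}, all fixed points lie in an open ball $\mathcal B\subset\mathcal X$ centered at zero. By Corollary~\ref{torus}, none lies on the boundary of the relatively open set
$$\mathcal O=\{(Z,\lambda)\in\mathcal B\times[0,1]:\ \|[\we]_s\|_\infty<\delta\}.$$
So the Leray--Schauder degree of $\mathrm{Id}-\mathcal K_\lambda$ on the slice $\mathcal O_\lambda$ does not depend on $\lambda$.

We have $0\in\mathcal O_0$. If $Z=\kappa\mathcal K_0(Z)$ with $0\le\kappa\le1$, the computation leading to \eqref{en} gives $J=0$. Then the equation for $a$ gives $a=0$, so $Z=0$. Hence the degree equals one. We obtain a periodic solution with $\lambda=1$ and $\|[\we]_s\|_\infty<\delta$.

\medskip
{\sc Step 2.} {\sl Passage to the limit.} Let $L\to\infty$. For every $\e\le\e_1$ we get a plane solution with $\lambda=1$ and $\|[\we]_s\|_\infty\le\delta$. The scale $s$ does not depend on $\e$. So Lemma~\ref{spread} gives \eqref{rate} uniformly in $\e$.

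Now let $\e\to0$. By \eqref{bounds}, the terms $\e\ve$ and $\e a$ tend to zero, and a subsequence of $(\ue,\be)$ converges weakly in $H^1_{loc}$. The limit is a $D$-solution of \eqref{MHD}$_{1,2,3}$, with the pressure given by de Rham's theorem. It still satisfies \eqref{rate}.

\medskip
{\sc Step 3.} {\sl Uniform convergence at infinity.} By \eqref{rate} and the Poincar\'e inequality, for every $R\ge1$,
$$\|\we\|_{H^1(B_1(x))}\le CR^{-1/2}+C_R\|\nabla\we\|_{L^2(B_R(x))}.$$
Letting first $|x|\to\infty$ and then $R\to\infty$, we see that the left side tends to zero as $|x|\to\infty$.

In $\Omega$, the field $\ue$ solves a Stokes system and $\be$ solves a Poisson equation. Both right-hand sides are bounded by $C(1+|\we|)|\nabla\we|$, which tends to zero in $L^{4/3}(B_1(x))$. The interior estimates for these equations give $\|\we\|_{W^{2,4/3}(B_{1/2}(x))}\to0$. By the Sobolev embedding, $\we(x)\to0$ uniformly as $|x|\to\infty$. This is \eqref{MHD}$_4$, and Theorem~\ref{main} is proved. \qed

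\begin{thebibliography}{99}
\small

\bibitem{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, \emph{Invent. Math.} 145 (2001).

\bibitem{Amick} C.J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, \emph{Acta Math.} 161 (1988).

\bibitem{BSS} C. Bardos, C. Sulem, P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988).

\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles} (1987).

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated compactness and Hardy spaces, \emph{J. Math. Pures Appl.} 72 (1993).

\bibitem{DHS} N. De Nitti, F. Hounkpe, S. Schulz, On Liouville-type theorems for the 2D stationary MHD equations, arXiv:2103.00551.

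\bibitem{DL} R.J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

\bibitem{FS} R. Finn, D.R. Smith, On the stationary solutions of the Navier--Stokes equations in two dimensions, \emph{Arch. Ration. Mech. Anal.} 25 (1967).

\bibitem{GW} D. Gilbarg, H.F. Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 5 (1978).

\bibitem{GC} H.P. Greenspan, G.F. Carrier, The magnetohydrodynamic flow past a flat plate, \emph{J. Fluid Mech.} 6 (1959).

\bibitem{GKR} J. Guillod, M. Korobkov, X. Ren, Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force, arXiv:2111.11042.

\bibitem{GMP} M.D. Gunzburger, A.J. Meir, J.S. Peterson, On the existence, uniqueness, and finite element approximation of solutions of the equations of stationary, incompressible magnetohydrodynamics, \emph{Math. Comp.} 56 (1991).

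\bibitem{Ha} H. Hasimoto, Magnetohydrodynamic wakes in a viscous conducting fluid, \emph{Rev. Mod. Phys.} 32 (1960).

\bibitem{KPR} M. Korobkov, K. Pileckas, R. Russo, On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains, \emph{Arch. Ration. Mech. Anal.} 233 (2019).

\bibitem{KR} M. Korobkov, X. Ren, Leray's plane stationary solutions at small Reynolds numbers, arXiv:2105.08898.

\bibitem{KR2} M. Korobkov, X. Ren, On basic velocity estimates for the plane steady-state Navier--Stokes system and its applications, arXiv:2405.17884.

\bibitem{KZ} M. Korobkov, Z. Zhuang, Sharp basic velocity estimates for the plane steady Navier--Stokes equations through vorticity, arXiv:2609.30844.

\bibitem{Leray} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math. Pures Appl.} 12 (1933).

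\bibitem{MM} M. Marcus, V.J. Mizel, Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems, \emph{Bull. Amer. Math. Soc.} 79 (1973).

\bibitem{SZ} Y. Sun, G. Zhang, A Liouville theorem for steady Navier--Stokes flows in the upper half-plane, arXiv:2611.41359.

\bibitem{WW} W. Wang, Y. Wang, Liouville-type theorems for the stationary MHD equations in 2D, arXiv:1808.06234.

\bibitem{We} N.O. Weiss, The expulsion of magnetic flux by eddies, \emph{Proc. Roy. Soc. London A} 293 (1966).

\bibitem{Wh} G.T. Whyburn, \emph{Topological Analysis}, Princeton University Press, 1958.

\bibitem{Y} V.I. Yudovich, Eleven great problems of mathematical hydrodynamics, \emph{Mosc. Math. J.} 3 (2003).

\end{thebibliography}

\end{document}
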